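\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal constant in the slope inequality]{The optimal constant in the Cornalba--Harris--Xiao inequality in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
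We study $n$-folds fibered over curves whose general fiber $F$ has generically finite canonical map. For every $n\ge3$ we determine the largest constant $\lambda_n$ such that the slope is at least $\lambda_n-O(1/p_g(F))$, and we give an explicit error term. The constants are given by a recursion. The first ones are $\lambda_3=26/5$, $\lambda_4=936/179$ and $\lambda_5=8534/1767$. For $n=3$ no assumption on the canonical map is needed.

The inequalities of Hu--Zhang and of Codogni--Tasin--Viviani have $4$ in place of $\lambda_n$, while the inequality conjectured by Barja and Stoppino would have given $2n$. We find that $\lambda_n=4+2/n+O(n^{-2})$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $f\colon X\to B$ be a relatively minimal fibration of an $n$-fold over a curve, with general fiber $F$ of general type. When $\deg f_*\omega_{X/B}>0$, the ratio $K_{X/B}^n/\deg f_*\omega_{X/B}$ is the \emph{slope} of $f$. For $n=2$, Cornalba--Harris \cite{CH} and Xiao \cite{Xiao} bounded it from below by $4(g-1)/g$, where $g$ is the genus of $F$. Hyperelliptic families show that the constant $4$ is optimal.

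Barja and Stoppino \cite{BS} proposed the lower bound $nK_F^{n-1}/p_g(F)$ in general. If the canonical map of $F$ is generically finite, then $K_F^{n-1}\ge2(p_g(F)-n+1)$, so this would replace $4$ by $2n$. Hu and Zhang \cite{HZ} disproved the conjecture for all $n\ge3$ and asked for sharp bounds. For $n=3$ they found the lowest slopes $4/3$ and $2$, which occur for fibers with small invariants. For arbitrary fibers, improving on Ohno \cite{Ohno}, they proved
\begin{equation}\label{eq:HZ}
K_{X/B}^3\ge\frac{4K_F^2}{K_F^2+4}\deg f_*\omega_{X/B}
\end{equation}
\cite[Theorem 1.7]{HZ}. They also gave examples with $p_g(F)\to\infty$ whose slopes tend to $26/5$ \cite[\S2.4]{HZ}. Larger constants had been obtained by Barja \cite{Barja} for fibers without pencils of low gonality. In arbitrary dimension, Codogni, Tasin and Viviani \cite[Theorem E]{CTV} proved that
\begin{equation}\label{eq:CTV}
K_{X/B}^n\ge4\,\frac{p_g(F)-n+1}{p_g(F)}\deg f_*\omega_{X/B}
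\end{equation}
if the canonical map of $F$ is generically finite, and they left the question of sharpness open.

\begin{ques}\label{question}
What is the optimal leading constant in \eqref{eq:HZ} and in \eqref{eq:CTV}?
\end{ques}

\subsection{The slope inequality in arbitrary dimension}
We answer Question \ref{question} for every $n$. Define integers $b_k$ by
\begin{equation}\label{eq:b}
b_1=1,\qquad b_{k+1}=(2k+1)b_k-2(b_1+\dots+b_{k-1}).
\end{equation}
The sequence begins with $1,3,13,83,713$. Put
$$
\lambda_n=2+2\,\frac{(b_1+\dots+b_{n-1})^2}{b_1^2+\dots+b_{n-1}^2}.
$$

\begin{theorem}\label{main}
Let $f\colon X\to B$ be a relatively minimal fibration of an $n$-fold, $n\ge3$, with general fiber $F$ of general type. If $n\ge4$, suppose that the canonical map of $F$ is generically finite. Then
\begin{equation}\label{eq:main}
K_{X/B}^n\ge\lambda_n\left(\frac{p_g(F)-n+1}{p_g(F)+n-1}\right)^n\deg f_*\omega_{X/B}.
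\end{equation}
Moreover, $\lambda_n$ can be replaced by the larger number $16/3$, unless $F$ carries a pencil of varieties birational to double covers of $\PP^{n-2}$.
\end{theorem}

\begin{theorem}\label{main2}
Let $n\ge3$, let $B$ be any smooth curve, and put $\kappa=\lambda_n/2-1$. For each $p$ in an infinite arithmetic progression depending only on $n$, there is a fibration $f\colon X\to B$ of an $n$-fold such that
\begin{itemize}
\item[(1)] $X$ has Gorenstein canonical singularities and $K_{X/B}$ is ample;
\item[(2)] $p_g(F)=p$, and the canonical map of $F$ is a finite morphism of degree two onto a smooth rational normal scroll;
\item[(3)] the slope of $f$ equals
$$
\lambda_n-\frac{2\kappa(2n-1-\kappa)}{p+n-1-\kappa}.
$$
\end{itemize}
\end{theorem}

\begin{coro}
Fix $n\ge3$. The infimum of the slopes of the fibrations in Theorem \ref{main} with $p_g(F)\ge p$ tends to $\lambda_n$ as $p\to\infty$, and the difference has exact order $1/p$.
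\end{coro}

The limit is the same if one lets $K_F^{n-1}\to\infty$ instead, because the slope is always at least $K_F^{n-1}/p_g(F)$; see \eqref{eq:mu1}. Table \ref{table} compares the constants. It shows that the bound of Barja and Stoppino fails by a factor of about $n/2$. It also shows that $4$ is the best constant in \eqref{eq:CTV} that is independent of $n$, although it is not the best one for any single $n\ge3$.

\begin{table}[ht]
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & From \eqref{eq:HZ}, \eqref{eq:CTV} & Predicted by \cite{BS} & Optimal constant\\
\hline
$3$ & $4$ & $6$ & $26/5=5.2$\\
$4$ & $4$ & $8$ & $936/179\approx5.229$\\
$5$ & $4$ & $10$ & $8534/1767\approx4.830$\\
large & $4$ & $2n$ & $4+2/n+O(n^{-2})$\\
\hline
\end{tabular}
\smallskip
\caption{Leading constants in the slope inequality}\label{table}
\end{table}

We do not determine the minimal slope for each fixed value of $p_g(F)$. For small $p_g(F)$ the earlier inequalities are stronger than \eqref{eq:main}. For $n=3$ the coefficient in \eqref{eq:main} exceeds $4$ as soon as $p_g(F)\ge46$. The assumption on the canonical map cannot be removed for $n=4$; see \S\ref{further}.

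\subsection{The method of proof}
Xiao's method gives the constant $16/3$ unless $F$ has a pencil whose members $T$ are mapped to linear spaces by the canonical map. In that case we filter the pluricanonical forms on $F$ both by their Harder--Narasimhan slope and by their order along $T$. Each ray in the plane of these two parameters gives a filtration of the canonical ring of $T$. Integration in polar coordinates reduces Theorem \ref{main} to an inequality for the second moment of such a filtration (Theorem \ref{key}).

That inequality is false for arbitrary filtrations. It holds for ours because they inherit a semipositivity property from the family. The main case is a double cover of $\PP^{n-2}$ branched in degree $2n$. There we bound the successive minima of the filtration by adjunction along a chain of linear subspaces, and the recursion \eqref{eq:b} appears.

Several of the tools come from earlier work. Filtered linear series are used as in Boucksom--Chen \cite{BC}, and successive minima as in S.~Zhang \cite{Zhang}. The differentiation argument in Lemma \ref{lem:W} is that of \cite{EKL}. Lemma \ref{lem:adj} is modeled on Kawamata's subadjunction \cite{Kawamata2}. Lemma \ref{lem:basis} uses the basis type divisors of Fujita--Odaka \cite{FO}, and bases compatible with two filtrations as in \cite{AZ}. For $n=3$, the examples in Theorem \ref{main2} are those of \cite[\S2.4]{HZ}.

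\subsection*{Notation and conventions}
Fibrations are surjective morphisms of complex projective varieties with connected fibers. We call $f$ \emph{relatively minimal} if $X$ has canonical singularities and $K_X$ is $f$-nef. Throughout, $d=n-1$. We say \emph{sub-klt} and \emph{sub-lc} when the boundary need not be effective. For vanishing theorems, the connectedness theorem, inversion of adjunction and the semicontinuity of log canonical thresholds we refer to \cite{Kollar}.

\section{Proof of Theorem \ref{main2}}

\subsection{The constants}
Put
$$
\sigma_k=\sum_{i\le k}b_i,\qquad q_k=\sum_{i\le k}b_i^2,\qquad \theta_k=\frac{\sigma_k}{b_{k+1}},\qquad\kappa=\frac{\sigma_d^2}{q_d},
$$
so that $\theta_0=0$ and $\lambda_n=2+2\kappa$. The recursion reads
\begin{equation}\label{eq:rec}
\frac{b_{k+1}}{b_k}=2k+1-2\theta_{k-1},\qquad\theta_k=\frac{1+\theta_{k-1}}{2k+1-2\theta_{k-1}}.
\end{equation}
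The numbers $\theta_1,\dots,\theta_4$ are $\frac13,\frac4{13},\frac{17}{83},\frac{100}{713}$. By induction $0<\theta_k\le\frac1{2k-1}$ for $k\ge4$, because $\frac{2k-2}{4k^2-4k-5}\le\frac1{2k-1}$ for $k\ge5$. Hence for all $k\ge1$ we have $b_{k+1}\ge3b_k>0$ and
\begin{equation}\label{eq:theta}
\frac1{2k+1}\le\theta_k\le\min\left\{\frac13,\ \frac1{k+1},\ \frac{2k}{(2k-1)^2}\right\}.
\end{equation}
The number $\kappa$ lies between $(1+\theta_{d-1})^2/(1+\theta_{d-1}^2)$ and $(1+\theta_{d-1})^2$. Together with the values of $\lambda_3$ and $\lambda_4$, this gives $4<\lambda_n<16/3$ and $\lambda_n=4+2/n+O(n^{-2})$.

\subsection{The construction}
Let $S=\PP^1\times B$. Let $D$ be a very ample divisor on $S$ which is the sum of the pullbacks of a divisor of degree $a\ge3$ on $\PP^1$ and a divisor of degree $\beta$ on $B$. Put
$$
Y=\PP\bigl(\CO_S(b_1D)\oplus\dots\oplus\CO_S(b_dD)\bigr),
$$
with tautological divisor $H$ and coordinates $x_i\in H^0(H-b_iD)$. By \eqref{eq:b}, the monomials
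$$
M_k=x_k^{2k+3}x_{k+1}(x_{k+2}\cdots x_d)^2\qquad(1\le k<d)
$$
are sections of $(2d+2)H-2\sigma_dD$. So is $cx_d^{2d+2}$ for every section $c$ of the very ample divisor $((2d+2)b_d-2\sigma_d)D$. Let $\Sigma$ be a general member of the linear system spanned by all these sections.

\begin{lemma}
The pair $(Y,\frac12\Sigma)$ is klt.
\end{lemma}

\begin{proof}
The base ideal is the monomial ideal $\mathfrak a=(M_1,\dots,M_{d-1},x_d^{2d+2})$. By Bertini's theorem it suffices to show that $(Y,\mathfrak a^{1/2})$ is klt, and this can be tested on monomial valuations. Let $v_i\ge0$ be weights with $\min v_i=0$, and suppose that $v(\mathfrak a)\ge2\sum v_i$. For $M_k$ this means that
$$
(2k+3)v_k\ge v_{k+1}+2(v_1+\dots+v_k).
$$
So $v_k=0$ implies $v_{k+1}=0$, and therefore $v_d=0$. The monomial $x_d^{2d+2}$ now forces $v=0$.
\end{proof}

Let $X\to Y$ be the double cover branched along $\Sigma$. It is Gorenstein and klt, hence canonical.

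\subsection{Calculations}
The divisor $K_{X/B}$ is the pullback of the ample divisor $H+K_{S/B}$. Put $L_i=b_iD+K_{S/B}$, of bidegree $(ab_i-2,\beta b_i)$. The direct image of $\omega_{X/B}$ on $S$ is $\bigoplus\CO_S(L_i)$. This proves (1) and (2) with $p=a\sigma_d-d$, and it gives
\begin{align*}
\deg f_*\omega_{X/B}&=\sum(ab_i-1)\beta b_i=\beta(aq_d-\sigma_d),\\
K_{X/B}^n&=2\sum_{i\le j}L_iL_j=2\beta(aq_d-\sigma_d)+2\beta\sigma_d(p-n).
\end{align*}
The slope is $2+2\kappa(p-n)/(p+d-\kappa)$, which is the number in (3). Theorem \ref{main2} is proved.

\subsection{Further remark}\label{further}
Following Kobayashi \cite{Kobayashi}, take the $\PP(1,1,2,5)$-bundle over $S$ whose coordinates $x_1,x_2,y,z$ are attached to $3D,3D,4D,10D$. Let $X$ be the hypersurface $z^2=y^5+\varphi(x_1,x_2)$, where $\varphi$ has degree ten and general coefficients in $H^0(10D)$. Then $X$ is a smooth $4$-fold and $\omega_{X/S}=\CO_X(1)$. As $a\to\infty$ we have $p_g(F)\to\infty$, and $K_{X/B}^4$ and $\deg f_*\omega_{X/B}$ are asymptotic to $43D^2$ and $9D^2$. Since $43/9<\lambda_4$, Theorem \ref{main} fails for $n=4$ without its hypothesis.

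\section{Set up and reduction to a pencil}

\subsection{Setting}
Let $f$ be as in Theorem \ref{main}, and put $p=p_g(F)$. From now on $F$ is the geometric generic fiber, defined over the uncountable algebraically closed field $\Bbbk=\overline{\mathbb C(B)}$. We also write $F$ for the numerical class of a fiber. For a variety $V$ with canonical singularities, put $R_m(V)=H^0(V,mK_V)$.

The bundles $E_m=f_*\CO_X(mK_{X/B})$ do not change when $X$ is replaced by a resolution, and they are nef \cite{Kawamata}. By relative base point freeness, $K_{X/B}$ is therefore nef. In particular \eqref{eq:main} is trivial if $n=3$ and $p\le2$, and we may assume that $p>d$. For divisible $m$, Riemann--Roch and relative vanishing give
\begin{equation}\label{eq:RR}
\deg E_m=\frac{m^n}{n!}K_{X/B}^n+O(m^{d}).
\end{equation}

Let $E_m^t\subset E_m$ be the part of the Harder--Narasimhan filtration with slopes at least $t$. For $0\ne u\in R_m(F)$, let $\mu(u)$ be the largest $t$ with $u\in E_m^t\otimes\Bbbk$. Then $\mu(u)\ge0$, $\mu(uu')\ge\mu(u)+\mu(u')$, and $\deg E_m=\int_0^\infty\operatorname{rank}E_m^t\,dt$. We use three known results.

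\textbf{Fact 1} (\cite{Xiao,Ohno,CTV}). \emph{Let $t$ be a Harder--Narasimhan slope of $E_l$. Let $\pi\colon X'\to X$ be a resolution on which the relative linear system $E_l^t$ has free moving part, and let $Z\ge0$ be its fixed part in $l\pi^*K_{X/B}$. Then $l\pi^*K_{X/B}-Z-tF$ is nef.}

\textbf{Fact 2}. \emph{Let $f'\colon X'\to B$ be a fibration with $X'$ smooth, $L$ a divisor, and $D$ an effective $\QQ$-divisor with simple normal crossing support. If $L-D-tF$ is nef, and big on the general fiber, then all Harder--Narasimhan slopes of $f'_*\CO_{X'}(K_{X'/B}+L-\lfloor D\rfloor)$ are at least $t$.}

For $t=0$ and $L-D$ semiample, this is the semipositivity theorem for adjoint sheaves \cite[Chapter 2]{Viehweg}. To reduce to that case, lower $t$ slightly so that $L-D-tF$ is big, and perturb $D$ so that it is ample. Then make a base change, unramified over the degenerate fibers of the pair, after which $t$ is an integer.

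\textbf{Fact 3} (\cite[Proposition 2.1]{CTV}). \emph{Let $V$ be smooth of general type and of dimension $e\ge2$. Let $P,P'$ be base point free divisors, with $P'$ big and with the image of $|P|$ of dimension $k\ge1$. Then $P^kP'^{e-k}\ge2(h^0(P)-k)$.} For $e=1$ and $P$ special, the same holds by Clifford's theorem.

\subsection{The cases given by Xiao's method}
By a \emph{pencil} we mean a fibration $g\colon F'\to\Gamma$ over a smooth curve, where $F'$ is the geometric generic fiber of a resolution of $X$. Its very general fiber $T$ is of general type and of dimension $d-1$. We call the pencil \emph{thin} if the image of $R_1(F)\to R_1(T)$ lies in the span of $d$ algebraically independent elements of $R_1(T)$.

\begin{prop}\label{prop:xiao}
If $F$ has no thin pencil, then
$$
K_{X/B}^n\ge\frac{16}3\left(\frac{p-d}{p+d}\right)^2\deg E_1.
$$
\end{prop}

\begin{proof}
A canonical pencil on a surface is thin. So the canonical map of $F$ is generically finite also when $n=3$.

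Let $\mu_1>\dots>\mu_\ell$ be the Harder--Narasimhan slopes of $E_1$, and let $r_i$ be the rank of $E_1^{\mu_i}$. Put $\mu_{\ell+1}=0$ and $\delta_i=\mu_i-\mu_{i+1}$. Let $N_1,\dots,N_\ell$ be the nef classes of Fact 1 on a common resolution, and put $N_{\ell+1}=\pi^*K_{X/B}$ and $P_i=N_i|_{F'}$. The classes $N_{i+1}-N_i-\delta_iF$ are pseudo-effective. Hence
\begin{equation}\label{eq:mu1}
K_{X/B}^n\ge\mu_1K_F^d,
\end{equation}
and for every product $G$ of $n-q$ nef classes,
\begin{equation}\label{eq:step}
(N_{i+1}^q-N_i^q)G\ge q\delta_iP_i^{q-1}G|_{F'}.
\end{equation}

Let $o$ be the first index for which the image of $|P_o|$ has dimension at least two. For $o\le i\le\ell$, Fact 3 gives $P_iP_\ell^{d-1}\ge P_i^2P_\ell^{d-2}\ge2(r_i-d)$.

The systems with $i<o$ and $r_i\ge2$, if there are any, are composed with one pencil, and $P_i$ is numerically at least $(r_i-1)T$. This pencil is not thin, so the image of $R_1(F)$ in $R_1(T)$ has dimension at least $d+1$. By Fact 3, $TP_\ell^{d-1}\ge4$. Also $TP_oP_\ell^{d-2}\ge2$, since $|P_o|$ is nonconstant on the nonrational curve cut out on $T$ by $d-2$ general members of $|P_\ell|$.

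Put $D'=\sum_{i<o}\delta_i(r_i-1)$ and $D''=\sum_{i\ge o}\delta_i(r_i-d)$. Summing \eqref{eq:step} with $q=2$ and $G=N_\ell^{n-2}$ gives
$$
K_{X/B}^n\ge8D'+4D''.
$$
Summing it with $q=3$, $G=N_\ell^{n-3}$ for $i\ge o$, and with $q=2$, $G=N_oN_\ell^{n-3}$ for $i<o$, gives
$$
K_{X/B}^n\ge N_o^3N_\ell^{n-3}+6D''\ge4D'+6D''.
$$
Therefore $K_{X/B}^n\ge\frac{16}3(D'+D'')\ge\frac{16}3(\deg E_1-d\mu_1)$. By \eqref{eq:mu1} and $K_F^d\ge2(p-d)$,
$$
\left(1+\frac{8d}{3(p-d)}\right)K_{X/B}^n\ge\frac{16}3\deg E_1.
$$
The factor on the left is at most $(p+d)^2/(p-d)^2$.
\end{proof}

\section{Proof for fibers with a thin pencil}

\subsection{Admissible filtrations}
Let $T$ be a smooth variety of general type of dimension $d-1$ over $\Bbbk$, and fix an integer $h\ge1$. A \emph{filtration} is a function $\chi\ge0$ on the nonzero elements of the spaces $R_m(T)$, $h\mid m$, with the following properties. The sets $R_m^t=\{\chi\ge t\}\cup\{0\}$ are subspaces of $R_m(T)$; we have $\chi(uu')\ge\chi(u)+\chi(u')$; and $\chi(u)/\deg u$ is bounded. Its \emph{second moment} is
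$$
I(\chi)=\liminf_{m}\frac{n!}{m^n}\int_0^\infty2t\dim R_m^t\,dt,
$$
where $m$ runs through the factorials.

\begin{defi}
The filtration $\chi$ is \emph{admissible} if $\chi(u)\ge\frac{m-1}l\chi(s)$ whenever $s\in R_l(T)$ and $u\in R_m(T)$ are such that
\begin{equation}\label{eq:adm}
\left(T,\ \tfrac{m-1}l\dv(s)-\dv(u)\right)\ \text{is sub-klt}.
\end{equation}
\end{defi}

The log canonical class of the pair in \eqref{eq:adm} is trivial. The condition can thus be tested on any model of $T$ with canonical singularities.

\begin{theorem}\label{key}
Let $\chi$ be admissible. Let $x_1,\dots,x_d\in R_1(T)$ be algebraically independent, with $\chi(x_i^h)\ge ha_i\ge0$. Then
$$
I(\chi)\ge\lambda_n(a_1^2+\dots+a_d^2).
$$
If $(x_1:\dots:x_d)$ does not have degree two, then $\lambda_n$ can be replaced by $6$.
\end{theorem}

This is proved in Sections \ref{sec:double} and \ref{sec:remaining}. We first deduce Theorem \ref{main} from it.

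\subsection{Leading coefficients}
Let $g\colon F'\to\Gamma$ be a pencil, $y\in\Gamma$ a very general point, and $T=g^{-1}(y)$. Fix a local parameter at $y$. Each nonzero $u\in R_m(F)$ then has a leading coefficient $\bar u\in R_m(T)$ along $T$. For an integer $j\ge0$ and a real $t\ge0$, consider the vector space
$$
W^m_{j,t}=\{\bar u: u\in R_m(F),\ \ord_Tu=j,\ \mu(u)\ge t\}\cup\{0\}.
$$
By construction,
\begin{equation}\label{eq:degW}
\deg E_m=\sum_{j\ge0}\int_0^\infty\dim W^m_{j,t}\,dt.
\end{equation}

\begin{lemma}\label{lem:W}
The following statements hold.
\begin{itemize}
\item[(1)] $W^m_{j+1,t}\subset W^m_{j,t}$.
\item[(2)] The restriction $H^0(F',m(K_{F'}+2T))\to R_m(T)$ is surjective.
\item[(3)] Let $s\in R_l(F)$, $j=\ord_Ts$ and $c=(m-1)/l>0$. If $\bar s$ and $u\in R_m(T)$ satisfy \eqref{eq:adm}, then $u\in W^m_{i,c\mu(s)}$ for every integer $i$ with $0\le i<cj-1$.
\end{itemize}
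\end{lemma}

\begin{proof}
(1) Since $y$ is very general, an element $u$ of $E_m^t\otimes\Bbbk$ of order $j+1$ along $T$ extends to a family $u_{y'}$ in the same space, of order $j+1$ along $g^{-1}(y')$. Its derivative at $y'=y$ has order $j$ and leading coefficient $-(j+1)\bar u$.

(2) The bundle $g_*\omega_{F'/\Gamma}^m$ is nef \cite{Kawamata}. So all slopes of $g_*\omega_{F'}^m((2m-1)y)$ are at least $2mg(\Gamma)-1>2g(\Gamma)-2$, and its $H^1$ vanishes.

(3) Put $t=\mu(s)$. Take $\pi\colon X'\to X$ and $Z$ as in Fact 1, such that the pencil is a morphism on $F'$ and $Z+K_{X'/X}$ has simple normal crossing support. Only countably many such models are needed. Hence we may assume that $T$ is a smooth fiber on $F'$ and does not lie in this support. For a rational $c'<c$ close to $c$, put
\begin{align*}
D&=c'Z+(m-1)K_{X'/X},\\
\Delta&=c'\bigl(\pi^*\dv_F(s)-jT\bigr)+(m-1)K_{F'/F}.
\end{align*}
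Then $\Delta\ge D|_{F'}$, the support of $\Delta$ does not contain $T$, and $\Delta|_T\le c\dv(\bar s)$. Thus $u$ lies in the multiplier ideal of $\Delta|_T$. The divisor
$$
(m-1)K_{F'}-(i+1)T-\Delta\equiv(c-c')l\,\pi^*K_F+(c'j-i-1)T
$$
is nef and big. By Kawamata--Viehweg vanishing on a log resolution of $T+\Delta$, there is $\tilde u\in R_m(F)$ of order $i$ along $T$, with leading coefficient $u$ and $\dv_{F'}(\tilde u)\ge\lfloor\Delta\rfloor$.

So $\tilde u$ lies in the geometric generic fiber of $f'_*\CO_{X'}(mK_{X'/B}-\lfloor D\rfloor)\subset E_m$, where $f'=f\circ\pi$. By Fact 1, the class
$$
(m-1)K_{X'/B}-D-c'tF\equiv c'(l\pi^*K_{X/B}-Z-tF)+(c-c')l\,\pi^*K_{X/B}
$$
is nef, and it is big on the general fiber. Fact 2 gives $\mu(\tilde u)\ge c't$. Since $\mu$ takes finitely many values on $R_m(F)$, this forces $\mu(\tilde u)\ge ct$ when $c'$ is close enough to $c$.
\end{proof}

For real $j$ we put $W^m_{j,t}=W^m_{\max\{0,\lceil j\rceil\},t}$. These spaces decrease in $j$ and in $t$.

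\subsection{Proof of Theorem \ref{main}}
By Proposition \ref{prop:xiao} we may assume that $g$ is a thin pencil. Choose $\xi\in R_1(F)$ for which $h=\ord_T\xi$ is maximal. As $\dim W^1_{j,0}\le d$ for all $j$, we have $(h+1)d\ge p$. Thus $h\ge1$ and
\begin{equation}\label{eq:h}
\frac h{h+2}\ge\frac{p-d}{p+d}.
\end{equation}
For $h\mid m$ write $m^+=m+2m/h$. For an angle $0<\alpha<\pi/2$ and $0\ne u\in R_m(T)$, define
$$
\chi_\alpha(u)=\max\bigl\{\rho\ge0: u\bar\xi^{\,2m/h}\in W^{m^+}_{\rho\cos\alpha,\ \rho\sin\alpha}\bigr\}.
$$
By Lemma \ref{lem:W}(2), the set on the right contains $0$. Orders of vanishing along $T$ are linearly bounded, so $\chi_\alpha$ is a filtration.

\textbf{Claim}: $\chi_\alpha$ is admissible.

Let $s\in R_l(T)$ and $u\in R_m(T)$ satisfy \eqref{eq:adm}, and put $\rho=\frac{m-1}l\chi_\alpha(s)$. Choose a lift $s_1\in R_{l^+}(F)$ of $s\bar\xi^{\,2l/h}$ which realizes $\chi_\alpha(s)$. The section $s_2=s_1^{m-1}\xi^{2l/h}$ has degree $l(m^+-1)$ and leading coefficient $s^{m-1}\bar\xi^{\,2lm/h}$. Moreover,
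$$
\tfrac1l\ord_Ts_2\ge\rho\cos\alpha+2,\qquad\tfrac1l\mu(s_2)\ge\rho\sin\alpha.
$$
The sections $\bar s_2$ and $u\bar\xi^{\,2m/h}$ define the same pair \eqref{eq:adm} as $s$ and $u$. Lemma \ref{lem:W}(3), with $c=1/l$ and $i=\lceil\rho\cos\alpha\rceil$, gives $\chi_\alpha(u)\ge\rho$. The claim follows.

If $x\in W^1_{j-2,t}$, then $x^h\bar\xi^{\,2}\in W^{h+2}_{hj,ht}$. Take a basis of $W^1_{0,0}$ compatible with the subspaces $W^1_{\rho\cos\alpha-2,\,\rho\sin\alpha}$, $\rho\ge0$. Since the pencil is thin, we can complete it to $d$ algebraically independent elements, giving $a_i=0$ to the new ones. Theorem \ref{key} yields
$$
I(\chi_\alpha)\ge\lambda_n\int_0^\infty2\rho\dim W^1_{\rho\cos\alpha-2,\ \rho\sin\alpha}\,d\rho.
$$
Now integrate over $\alpha$. By Fatou's lemma, \eqref{eq:degW} and \eqref{eq:RR},
\begin{align*}
\lambda_n\deg E_1&\le\lambda_n\iint_{j,t\ge0}\dim W^1_{j-2,t}\,dj\,dt\le\frac12\int_0^{\pi/2}I(\chi_\alpha)\,d\alpha\\
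&\le\liminf_m\frac{n!}{m^n}\iint_{j,t\ge0}\dim W^{m^+}_{j,t}\,dj\,dt\le\left(\frac{h+2}h\right)^nK_{X/B}^n.
\end{align*}
Together with \eqref{eq:h}, this proves \eqref{eq:main}. If $T$ is not birational to a double cover of $\PP^{d-1}$, the same argument works with $6$ in place of $\lambda_n$. This gives the last assertion of the theorem. \qed

\section{Theorem \ref{key} for double covers of volume two}\label{sec:double}

\subsection{Two numerical lemmas}
For $z\in\mathbb R^d$ write $\Phi(z)=(\sum z_i)^2+\sum z_i^2$. The first lemma holds for any $T$ and any filtration.

\begin{lemma}\label{lem:count}
Let $u_1,\dots,u_d\in R_N(T)$ define a generically finite map of degree $e$ to $\PP^{d-1}$, and suppose that $\chi(u_i)\ge Nz_i\ge0$. Then $I(\chi)\ge eN^{1-d}\Phi(z)$.
\end{lemma}

\begin{proof}
For some $l$ there are $e$ elements of $R_{lN}(T)$ which are linearly independent over $\Bbbk[u_1,\dots,u_d]$. Multiply them by the monomials $\prod u_i^{k_i}$ with $\sum k_i=m/N-l$. The products are linearly independent in $R_m(T)$ and have $\chi\ge N\sum k_iz_i$. Their number is asymptotic to $e(m/N)^{d-1}/(d-1)!$. The mean of $(\sum y_iz_i)^2$ over the standard simplex is $\Phi(z)/(d(d+1))$, and the lemma follows.
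\end{proof}

For $1\le k<d$ we define a threshold $\eta_k$. Put $\eta_1=1$. Put $\eta_2=14/3$ if $d=3$, and $\eta_2=13/3$ if $d\ge4$. For $k\ge3$ put
$$
\eta_k=\left(\frac1{2k-1}+\frac1{2(2k-1)^2}\right)b_{k+1}.
$$
Then $\eta_k\ge\sigma_k$, and
\begin{align}
\eta_k&\le\frac{b_{k+1}}{k+1}&&\text{unless }(d,k)=(3,2),\label{eq:eta1}\\
\eta_k&\le\left(\frac2{4k-1}+\frac1{(2k-1)^2}\right)b_{k+1}&&\text{for }k\ge2.\label{eq:eta2}
\end{align}

\begin{lemma}\label{lem:num}
Let $0\le z_i\le z_d=b_d$ for all $i$. Suppose that for some $k<d$ we have $z_1+\dots+z_k\ge\eta_k$, and $z_i\ge b_i$ for all $i>k$. Then $2\Phi(z)\ge\lambda_n\sum z_i^2$.
\end{lemma}

\begin{proof}
We must show that $Q=(\sum z_i)^2/\sum z_i^2$ is at least $\kappa$. If $Q<2$ and $j<d$, then $\sum z_i^2>\frac12(\sum z_i)^2\ge z_j\sum z_i$, so $\partial Q/\partial z_j>0$. Thus $\min\{Q,2\}$ is nondecreasing in $z_1,\dots,z_{d-1}$. As $\kappa<2$, we may assume that $z_1+\dots+z_k=\eta_k$ and $z_i=b_i$ for $i>k$. Then
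$$
\Bigl(\sum z_i\Bigr)^2\ge\sigma_d^2+2\sigma_d(\eta_k-\sigma_k),\qquad\sum z_i^2\le q_d+\eta_k^2-q_k.
$$
So it suffices to check that
$$
\frac{2q_d}{\sigma_d}(\eta_k-\sigma_k)\ge\eta_k^2-q_k.
$$
The ratio $2q_d/\sigma_d$ increases with $d$. It exceeds $20$ for $d=3$ and $140$ for $d\ge4$, and it is at least $\frac32b_d$ by \eqref{eq:theta}.

For $k=1$ both sides vanish. For $k=2$ use $20\cdot\frac23>\frac{106}9$ if $d=3$, and $140\cdot\frac13>\frac{79}9$ if $d\ge4$. For $k=3$ we have $\eta_3=18.26$ and $140\cdot1.26>18.26^2-179$. For $k\ge4$ put $U=(b_{k+1}/(2k-1))^2$. The left side is at least $\frac34U$. Since $q_k\ge b_k^2\ge(b_{k+1}/(2k+1))^2$, the right side is at most $\bigl((\frac{15}{14})^2-(\frac79)^2\bigr)U<\frac34U$.
\end{proof}

\subsection{Successive minima}
The rest of this section proves the following case.

\begin{prop}\label{prop:double}
Theorem \ref{key} holds if the canonical model of $T$ is a double cover of $\PP=\PP^{d-1}$ branched along a hypersurface $\varphi=0$ of degree $2d+2$.
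\end{prop}

Put $\Lambda=\frac12\dv(\varphi)$. Then $(\PP,\Lambda)$ is klt, $K_\PP+\Lambda$ has degree one, and $x_1,\dots,x_d$ are coordinates on $\PP$. After reordering and rescaling we may assume that $a_1\le\dots\le a_d=b_d$. Let $H$ be the hyperplane $x_d=0$.

For an effective $\QQ$-divisor $\Delta$ on $\PP$ and an irreducible subvariety $Z$, put
$$
w(\Delta)=\sup\{c\chi(s):\Delta=c\dv(s)\},\qquad\zeta(Z)=\sup_{Z\not\subset\operatorname{Supp}\Delta}\frac{w(\Delta)}{\deg\Delta}.
$$
The function $w$ is homogeneous and superadditive, and $w(H)\ge b_d$. If $u$ is a form of degree $m$ with $h\mid m$, and $\deg\Delta\le m-1$, then
\begin{equation}\label{eq:adm2}
(\PP,\Lambda+\Delta-\dv u)\text{ is sub-lc}\quad\Longrightarrow\quad\chi(u)\ge w(\Delta).
\end{equation}
Indeed, the pair becomes sub-klt when $\Delta$ is replaced by $(1-\varepsilon)\Delta$. We then add a general divisor to reach degree $m-1$, pull back to the double cover, and use admissibility.

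For $1\le k\le d$, let $\zeta_k$ be the minimum of $b_d$ and $\inf\{\zeta(Z):\dim Z=k-1\}$. A subvariety of dimension $k-1$ is not contained in $x_k=\dots=x_d=0$. Hence $\zeta_k\ge a_k$ and $\zeta_d=b_d$.

Given $\varepsilon>0$, we can choose forms $u_d,u_{d-1},\dots,u_1$ in turn, with $\chi(u_k)/\deg u_k\ge\zeta_k-\varepsilon$, so that $u_k$ vanishes on no component of $u_{k+1}=\dots=u_d=0$. Replacing them by powers, we give them the same degree. Lemma \ref{lem:count} then shows that
$$
I(\chi)\ge2\Phi(\zeta_1,\dots,\zeta_d).
$$
By Lemma \ref{lem:num}, it remains to find $k_0<d$ such that
\begin{equation}\label{eq:goal}
\zeta_1+\dots+\zeta_{k_0}\ge\eta_{k_0},\qquad\zeta_k\ge b_k\quad\text{for }k>k_0.
\end{equation}
From now on we keep $x_d$ and allow the other coordinates to change.

\begin{lemma}\label{lem:point}
Let $\tau>0$. Suppose that $(\PP,\Lambda+\tau H)$ is lc at a closed point $P$ which lies on an lc center of dimension $\delta$. Then $(\delta+1+\tau)\zeta(P)\ge\tau b_d$.
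\end{lemma}

\begin{proof}
The threshold of the maximal ideal of $P$ for this pair is at most $\delta$. This is seen on a log resolution for a general point of the center, and it follows for $P$ by semicontinuity. Lower $\tau$ slightly and add general hyperplanes through $P$ with small coefficients. We get $\Delta\ge(\tau-\varepsilon)H$, of degree at most $\tau+\delta+\varepsilon$, such that $(\PP,\Lambda+\Delta)$ is lc at $P$ and $P$ is an isolated non-klt point.

Fix a multiple $m>\tau+\delta+2$ of $h$. Add to $\Delta$ a divisor which misses $P$ and has $w/\deg\ge\zeta(P)-\varepsilon$, so that the total degree is $m-1-\varepsilon$. By Nadel vanishing there is a form $u$ of degree $m$, with $u(P)\ne0$, which lies in the multiplier ideal of $\Lambda+\Delta$ away from $P$. By \eqref{eq:adm2}, $m\zeta(P)\ge\chi(u)\ge w(\Delta)$. Letting $\varepsilon\to0$ gives $m\zeta(P)\ge\tau b_d+(m-1-\tau-\delta)\zeta(P)$.
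\end{proof}

\subsection{A chain of log canonical centers}
Put $\varphi_d=\varphi$. For $k=d-1,d-2,\dots$ expand the form $\varphi_{k+1}(x_1,\dots,x_{k+1})$, of degree $2k+4$, as
$$
\varphi_{k+1}=\psi_k+x_{k+1}g_k+x_{k+1}^2\varphi_k+x_{k+1}^3(\cdots),\qquad\psi_k,g_k,\varphi_k\in\Bbbk[x_1,\dots,x_k].
$$
Suppose that $k\ge2$, $\psi_k=0$, $g_k\ne0$, and $g_k$ has a linear factor of multiplicity at least $2k+2$. In that case change $x_1,\dots,x_k$ so that $g_k=x_k^{2k+2}\ell_k$ with $\ell_k$ linear, and continue. Otherwise stop and put $k_0=k$. Thus $1\le k_0<d$, and
\begin{equation}\label{eq:chain}
\varphi_{i+1}=x_{i+1}x_i^{2i+2}\ell_i+x_{i+1}^2\varphi_i+x_{i+1}^3(\cdots)\qquad(k_0<i<d).
\end{equation}
For $k_0\le k<d$, let $L_k\cong\PP^{k-1}$ be the subspace $x_{k+1}=\dots=x_d=0$.

Fix such a $k$. Let $Z$ be either $L_k$ or a prime divisor of $L_k$ with local equation $y$. In the second case we work in local analytic coordinates at a general point of $Z$. We construct a monomial valuation $v$ with center $Z$. Put $v_y=0$ in the first case, and $v_y=v(y)=1$ in the second. Write $v_i=v(x_i)$ and $V_i=v_y+v_{k+1}+\dots+v_i$ for $i>k$. Suppose we are given rational numbers $v_{k+1}\ge1$ and $A\ge0$ with $v(\varphi_{k+1})\ge2V_{k+1}-2A$. Define
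\begin{equation}\label{eq:v}
v_{i+1}=(2i+2)v_i+v(\ell_i)-2V_i+2A\qquad(k<i<d).
\end{equation}
By induction $v_{i+1}\ge2V_i$. Indeed, this follows from $V_i\le2v_i$ when $i\ge3$, and $i=2$ occurs only for $Z=L_1$, where $V_2=v_2$. So in \eqref{eq:chain} the first term has weight $2V_{i+1}-2A$, and the last has weight at least $2V_{i+1}$. It follows that $v(\varphi)\ge2V_d-2A$. Since $(\PP,\Lambda)$ is klt, \emph{the value $A=0$ is impossible}.

Write $x=x_{k+1}$. We use the following choices, where $\ini$ denotes the part of lowest weight.
$$
\begin{array}{c|c|c|c|c}
&Z&\text{terms of }\ini\varphi_{k+1}&v_{k+1}&A\\ \hline
\text{(a)}&L_k&\psi_k&1&1\\
\text{(b)}&L_k&xg_k&1&1/2\\
\text{(c)}&\text{divisor}&xy^e,\ x^2&e&1\\
\text{(d)}&\text{divisor}&xy^e,\ x^2y&e-1&1/2\\
\text{(e)}&\text{divisor}&xy^3,\ x^3&3/2&1/4
\end{array}
$$
For $Z=L_k$, either (a) or (b) applies, because $\psi_k=g_k=0$ would allow $A=0$.

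If $\psi_k=0$ and $Z$ is a divisor with $e=\ord_Zg_k\ge3$, then one of (c), (d), (e) applies. The cases (c) and (d) are those with $\ord_Z\varphi_k=0$ and $1$. Suppose that $\ord_Z\varphi_k\ge2$. Then $e=3$, since otherwise $v_{k+1}=2$ would allow $A=0$. Next, the coefficient of $x^3$ does not vanish on $Z$, since otherwise $v_{k+1}=1$ would allow $A=0$. This is (e).

In all five cases, put $\tau=A/v_d$ and $N=\operatorname{codim}Z$. The positive weights are distinct, so \eqref{eq:chain} gives
$$
\ini\varphi=\sum_ju_j\,\mathbf x^{m_j}.
$$
Here $\mathbf x$ denotes the $N$ coordinates of positive weight, and the $u_j$ are nonzero forms on $Z$ (units in cases (c)--(e)). There are $N$ terms. For $k<j<d$, the $j$-th one comes from $x_{j+1}x_j^{2j+2}\ell_j$. The terms in the table give the index $j=k$ and, in cases (c)--(e), the index $j=k-1$. All terms have weight $2V_d-2A$, so $v$ has log discrepancy zero for $(\PP,\Lambda+\tau H)$.

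The condition that all $\mathbf x^{m_j}$ have equal weight determines the weights one after another, up to a common factor. Hence the $m_j$ are affinely independent, and there are unique rational numbers $c_j$ such that
\begin{equation}\label{eq:c}
\sum c_j=1,\qquad\tfrac12\sum c_jm_j=(1,\dots,1,1-\tau).
\end{equation}

\begin{lemma}\label{lem:c}
All $c_j$ are positive. In case (b), $c_k\ge\frac{2k+1}{2k+2}$.
\end{lemma}

\begin{proof}
Let $m_{j,l}$ be the exponent of $x_l$ in $\mathbf x^{m_j}$. For $k<l<d$ put $C_l=\sum_{j\ge l}c_j$ and $t_l=\sum_{j\ge l}c_j(m_{j,l}-2)$. Put also $C_d=0$ and $t_d=2\tau$. For $k<l<d$, the $x_{l+1}$-coordinate of \eqref{eq:c} says that $c_l=t_{l+1}$. We show by descending induction that $t_l>0$ and $t_l\ge(2l-1)C_l$. If this holds for $l+1$, then $c_l>0$ and $(2l+2)c_l\ge(2l+1)C_l$. Hence $t_l\ge(2l+2)c_l-2C_l\ge(2l-1)C_l>0$.

Put $t=t_{k+1}$ and $C=C_{k+1}$. In case (a), $c_k=t/2$. In case (b), $c_k=t\ge(2k+1)C$ and $c_k+C=1$. In the other cases, let $\beta\in[0,2C]$ be the sum over $j>k$ of $c_j(2-m_{j,y})$, where $m_{j,y}$ is the exponent of $y$. Then $\beta<t$. The two remaining equations give $c_k=t$ in cases (c) and (d), with $2c_{k-1}=(e-2)t-\beta$ and $c_{k-1}=(e-2)t-\beta$ respectively. In case (e) they give $c_{k-1}=t-\beta$ and $c_k=t+c_{k-1}$.
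\end{proof}

Put $\Lambda_Z=\frac12\sum c_j\dv(u_j)$. It is zero near a general point of $Z$. For $Z=L_k$ and $k\ge2$, comparing degrees in \eqref{eq:c} gives $\deg\Lambda_Z=k+1+\tau$.

\begin{lemma}\label{lem:deg}
Let $U\subset Z$ be a smooth chart (a small general one in cases (c)--(e)), and let $\Theta$ be a boundary on $U$. Consider the pair
$$
\bigl(\Aff^N\times U,\ \tfrac12\dv(\ini\varphi)+\tau\dv(x_d)+\Theta-\Lambda_Z\bigr).
$$
If $(U,\Theta)$ is lc, this pair is sub-lc. If $(U,\Theta)$ is klt, it is sub-klt outside $0\times U$. Consequently, $(\PP,\Lambda+\tau H)$ is lc, with $Z$ as an lc center, at every point where $(U,\Lambda_Z)$ is lc.
\end{lemma}

\begin{proof}
By affine independence, rescaling the coordinates of $\Aff^N$ turns $\dv(\ini\varphi)$ into a general member of the linear system spanned by the $u_j\mathbf x^{m_j}$. By Bertini's theorem we may replace it by the ideal $\mathfrak b$ generated by these terms. Every valuation $v'$ satisfies
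$$
v'(\mathfrak b)\le\sum c_jv'(u_j\mathbf x^{m_j}).
$$
So by \eqref{eq:c}, the log discrepancies of our pair are at least those of the product of $(U,\Theta)$ with $\Aff^N$ and its coordinate hyperplanes. This proves the first assertion.

If $(U,\Theta)$ is klt, the lc places of the product are the monomial valuations in $\mathbf x$. For these, the displayed inequality is strict unless $v'$ is proportional to $v$, because all $c_j>0$. This proves the second assertion.

For the last one take $\Theta=\Lambda_Z$. The weights $v$ degenerate $\varphi$ to $\ini\varphi$, and log canonicity is an open condition in this family.
\end{proof}

The next lemma compares $\tau$ with the recursion \eqref{eq:b}.

\begin{lemma}\label{lem:compare}
Let $\gamma>0$ satisfy $\gamma v_y+(k+1-\gamma)A\ge\theta_k(\gamma v_{k+1}+A)$. Then
$$
\frac{\tau b_d}{\gamma+\tau}\ge\frac{A\,b_{k+1}}{\gamma v_{k+1}+A}.
$$
In particular, in case (b),
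\begin{equation}\label{eq:caseb}
\frac{\tau b_d}{k-\theta_{k-1}+\tau}\ge b_k.
\end{equation}
\end{lemma}

\begin{proof}
Put $w_i=\gamma v_i+A$ and $S_i=\gamma V_i+(i+1-\gamma)A$, where $V_k=v_y$. Then $S_i=S_{i-1}+w_i$. Since $v(\ell_i)\le v_i$, \eqref{eq:v} gives $w_{i+1}\le(2i+1)w_i-2S_{i-1}$. If $S_{i-1}\ge\theta_{i-1}w_i$, then \eqref{eq:rec} shows that $w_{i+1}/w_i\le b_{i+1}/b_i$ and $S_i\ge\theta_iw_{i+1}$. The hypothesis is $S_k\ge\theta_kw_{k+1}$, so by induction $w_d/b_d\le w_{k+1}/b_{k+1}$. As $\tau/(\gamma+\tau)=A/w_d$, the first assertion follows. In case (b), $\gamma=k-\theta_{k-1}$ satisfies the hypothesis with equality, and $2\gamma+1=b_{k+1}/b_k$.
\end{proof}

\subsection{Adjunction}
In this subsection we are in case (b), with $k\ge2$ and $L=L_k$.

\begin{lemma}\label{lem:adj}
Let $0\le\Theta\le\Lambda_L$, and let $\Delta$ be an effective $\QQ$-divisor on $\PP$ whose support does not contain $L$. Suppose that $(L,\Theta+\Delta|_L)$ is klt and that $\deg\Theta+\deg\Delta<k$. Then
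$$
(k+1+\tau-\deg\Theta)\,\zeta(L)\ge\tau b_d+w(\Delta).
$$
\end{lemma}

\begin{proof}
Put $G=\Lambda_L-\Theta$. Let $w_G$ be the supremum of $w(\tilde G)$ over the effective $\QQ$-divisors $\tilde G$ on $\PP$ with $\tilde G|_L=G$. Then $w_G\le(\deg G)\zeta(L)$, so it suffices to show that $w_G\ge\tau b_d+w(\Delta)$.

Fix an integer $r\ge1$ such that $rG=\dv(u)$ for a form $u$ on $L$ whose degree $m$ is divisible by $h$. For any $\tilde G$ as above, put $\Delta^+=\tau H+\Delta+(r-1)\tilde G$. Then $\deg\Delta^+<m-1$. Let $\nu\colon Y\to\PP$ be a log resolution of $\Lambda+\Delta^+$ which dominates the weighted blow-up given by $v$, and let $E\subset Y$ be the divisor of $v$. Write
$$
K_Y+E+\Xi=\nu^*(K_\PP+\Lambda+\Delta^+).
$$
Over a chart $U\subset L$, the weighted blow-up is the quotient of $(\Aff^N\setminus0)\times\Aff^1\times U$ by $\mathbb G_m$, and $E$ corresponds to $0\in\Aff^1$. By adjunction, $(E,\Xi|_E-r\nu^*G)$ is crepant to the $\mathbb G_m$-quotient of the pair in Lemma \ref{lem:deg}, taken outside $0\times U$ and with $\Theta+\Delta|_L$ in place of $\Theta$. Hence it is sub-klt. This means that $u$ defines a section of $(m\nu^*H-\lfloor\Xi\rfloor)|_E$.

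We have
$$
m\nu^*H-\lfloor\Xi\rfloor-E\equiv K_Y+\{\Xi\}+(m-1-\deg\Delta^+)\nu^*H,
$$
so this section extends to $Y$ by Kawamata--Viehweg vanishing. The negative part of $\Xi$ is exceptional. Thus we obtain a form $\tilde u$ of degree $m$ with $\tilde u|_L=u$ and $\nu^*\dv(\tilde u)\ge\lfloor\Xi\rfloor$. The pair $(\PP,\Lambda+\Delta^+-\dv\tilde u)$ is sub-lc, and \eqref{eq:adm2} gives
$$
rw_G\ge\chi(\tilde u)\ge\tau b_d+w(\Delta)+(r-1)w(\tilde G).
$$
Now take the supremum over $\tilde G$.
\end{proof}

\begin{lemma}\label{lem:basis}
If $\zeta_1+\dots+\zeta_{k-1}\ge\sigma_{k-1}$, then $\zeta(L)\ge b_k$.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_M$ be any basis of $H^0(L,\CO(m))$. We first note that $\frac k{mM}\sum\dv(e_i)$ is an lc boundary. To test this on a given valuation, we may pass to a basis compatible both with the valuation and with a monomial order, since the sum of the values can only increase. The product of such a basis has leading monomial $(x_1\cdots x_k)^{mM/k}$, so the assertion follows by semicontinuity.

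Given $\varepsilon>0$, choose forms $u_k,\dots,u_1$ of one degree, with no common zero on $L$, whose ratios $\chi/\deg$ are at least $\zeta(L)-\varepsilon,\ \zeta_{k-1}-\varepsilon,\dots,\zeta_1-\varepsilon$. The corresponding Veronese ring of $L$ is a finite free module over $\Bbbk[u_1,\dots,u_k]$. So it has a basis consisting of monomials in the $u_i$ times finitely many fixed forms. Taking this basis in large degree, we get a divisor $\Delta$ of degree $k$ on $\PP$, with $(L,\Delta|_L)$ lc and
$$
w(\Delta)\ge\zeta(L)+\sigma_{k-1}-(k+1)\varepsilon.
$$
Apply Lemma \ref{lem:adj} to $\Theta=0$ and $(1-\varepsilon)\Delta$, and let $\varepsilon\to0$. This gives $(k+\tau)\zeta(L)\ge\tau b_d+\sigma_{k-1}$. By \eqref{eq:caseb}, the right side is at least $(k+\tau)b_k$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:double}}
We verify \eqref{eq:goal}.

\textbf{Step 1}: \emph{points off the chain.} Suppose that $L_i$ is in case (b), with $i\ge2$, and that $P\in L_i$ satisfies $\mult_Pg_i\le2$. Then $\mult_P\Lambda_{L_i}\le1$, so $(L_i,\Lambda_{L_i})$ is lc at $P$. By Lemmas \ref{lem:deg} and \ref{lem:point}, and by \eqref{eq:caseb},
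\begin{equation}\label{eq:off}
\zeta(P)\ge\frac{\tau b_d}{i+\tau}\ge\frac{i-\theta_{i-1}}i\,b_i\ge\frac56b_i.
\end{equation}
For $k_0<i<d$ this applies to all points of $L_i\setminus L_{i-1}$. Points outside $H$ have $\zeta\ge b_d$. So for $k_0\le k<d$, every subvariety not contained in $L_k$ has $\zeta\ge\frac56b_{k+1}$. All bounds claimed below for $\zeta_k$ and $\zeta_{k-1}$ are smaller than this. It is therefore enough to prove them for subvarieties of $L_k$.

\textbf{Step 2}: \emph{the end of the chain.} Put $k=k_0$. We show that $\zeta_1+\dots+\zeta_k\ge\eta_k$.

\emph{Case 1: $\psi_k\ne0$.} Apply Lemma \ref{lem:point} at a general point of $L_k$, and Lemma \ref{lem:compare} with $\gamma=k$. The hypothesis of the latter is $\theta_k\le1/(k+1)$. We get $\zeta_k\ge b_{k+1}/(k+1)$. By \eqref{eq:eta1} this suffices, except that for $(d,k)=(3,2)$ we also need $\zeta_1\ge1/3$.

In that case $C=\dv(\varphi)$ is a plane octic with ADE singularities which does not contain $H$. The threshold of an ADE curve singularity is $\frac12$ plus the inverse of its Coxeter number. The Milnor numbers of $C$ are at most $49$, so $(\PP^2,\frac{49}{96}C)$ is lc. By inversion of adjunction, so is $(\PP^2,H+\frac18C)$. A convex combination shows that $(\PP^2,\frac12C+\frac1{37}H)$ is lc. Thus at each $P\in H$ the threshold of $H$ is at least $1/37$. If it is less than $1$, then $P$ is an lc center, and Lemma \ref{lem:point} gives $\zeta(P)\ge13/38$. Otherwise $H$ is an lc center, and $\zeta(P)\ge13/3$. Hence $\zeta_1>1/3$.

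\emph{Case 2: $\psi_k=0$ and $k=1$.} Lemma \ref{lem:point} and \eqref{eq:caseb} give $\zeta_1\ge b_1=\eta_1$.

\emph{Case 3: $\psi_k=0$ and $k\ge2$.} Now $g_k$ has degree $2k+3$, and all its irreducible factors have multiplicity at most $2k+1$. By Lemma \ref{lem:c}, $\Lambda_{L_k}\ge\frac5{12}\dv(g_k)$. Lower to $1$ all coefficients of $\frac5{12}\dv(g_k)$ that exceed $1$. The result has degree at least $11/6$. This is clear if nothing is lowered, or if the lowered components have total degree at least two. Otherwise just one hyperplane is lowered, and the other components contribute at least $5/6$. After scaling we obtain $\Theta\le\Lambda_{L_k}$ of degree $7/4$, with all coefficients less than $1$.

The pair $(L_k,\Theta)$ is klt. If not, its non-klt locus has codimension $c\ge2$. Restrict to a general $\PP^c$, where this locus is finite and nonempty, and add a hyperplane that misses it. Since $7/4+1<c+1$, this contradicts the connectedness theorem.

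We apply Lemma \ref{lem:adj} with $\Delta=0$, and Lemma \ref{lem:compare} with $\gamma=k-3/4$. The hypothesis of the latter holds because $\gamma\le k-\theta_{k-1}$. The result is
\begin{equation}\label{eq:first}
\zeta_k\ge\frac{2b_{k+1}}{4k-1}.
\end{equation}

Next let $Z$ be a prime divisor of $L_k$, and put $e=\ord_Zg_k$. We claim that
\begin{equation}\label{eq:second}
\zeta(Z)\ge\frac{b_{k+1}}{(2k-1)^2}.
\end{equation}
For $e\le2$ this follows from \eqref{eq:off} and $b_{k+1}\le(2k+1)b_k$. For $3\le e\le2k+1$ we are in case (c), (d) or (e). In each of them $v_{k+1}\le4kA$, and the table gives
$$
\frac{k-1+2A}{(k-1)v_{k+1}+A}\ge\frac{2k}{(2k-1)^2}\ge\theta_k.
$$
So Lemma \ref{lem:compare} applies with $\gamma=k-1$. Together with Lemma \ref{lem:point} at a general point of $Z$, it gives $\zeta(Z)\ge b_{k+1}/(4k(k-1)+1)$. This is \eqref{eq:second}.

By \eqref{eq:first}, \eqref{eq:second} and \eqref{eq:eta2}, we have $\zeta_{k-1}+\zeta_k\ge\eta_k$.

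\textbf{Step 3}: \emph{going up the chain.} By Step 2, $\zeta_1+\dots+\zeta_{k_0}\ge\sigma_{k_0}$. Lemma \ref{lem:basis} now gives $\zeta_k\ge b_k$ for $k=k_0+1,\dots,d-1$ in turn. Since $\zeta_d=b_d$, this proves \eqref{eq:goal} and the proposition. \qed

\section{The remaining cases}\label{sec:remaining}

We finish the proof of Theorem \ref{key}. Let $e$ be the degree of the map $(x_1:\dots:x_d)\colon T\dashrightarrow\PP^{d-1}$. Since $T$ is not rational, $e\ge2$. Lemma \ref{lem:count}, applied to the $x_i^h$, gives
\begin{equation}\label{eq:A}
I(\chi)\ge e\Phi(a)\ge2e\sum a_i^2.
\end{equation}
This settles the case $e\ge3$.

Suppose that $e=2$. Then $T$ is birational to a normal double cover $T_1$ of $\PP^{d-1}$ whose branch divisor has some degree $2g+2$. Its dualizing sheaf is $\CO(g+1-d)$, so $g\ge d$. If $g=d$, then the inclusion $R_1(T)\subset H^0(\omega_{T_1})$ is an equality for dimension reasons. Thus $\omega_{T_1}$ is ample and generated by forms that are regular on a resolution. So $T_1$ is the canonical model, and Proposition \ref{prop:double} applies.

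It remains to treat $g>d$. We use a standard estimate; compare \cite{CEW}.

\begin{lemma}
If $g>d$, then $\vol(T)\ge2d/(d-1)$.
\end{lemma}

\begin{proof}
Take a smooth model $T$ on which the system spanned by the $x_i$ has free moving part $M$, and which maps to the canonical model. Let $K$ be the pullback of the canonical divisor of that model. Then $d-2$ general members of $|M|$ cut out a curve $C$ of genus $g$. For divisible $m$, Kawamata--Viehweg vanishing shows that $|K_T+mK+(d-2)M|$ restricts onto the free system $|K_C+mK|_C|$. It is a subsystem of $|(m+d-1)K_T|$, whose moving part is at most $(m+d-1)K$. Hence $(d-1)KC\ge2g-2\ge2d$. Finally, $\vol(T)\ge KM^{d-2}=KC$.
\end{proof}

Normalize so that $\max a_i=a_d=b_d$. Apply Lemma \ref{lem:count} to $x_d^N$ and $d-1$ general elements of $R_N(T)$, for divisible $N$. This gives
\begin{equation}\label{eq:B}
I(\chi)\ge2\vol(T)\,b_d^2\ge\frac{4d}{d-1}b_d^2.
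\end{equation}
Put $\eta=\eta_{d-1}$. If $a_1+\dots+a_{d-1}\ge\eta$, we conclude by \eqref{eq:A} and Lemma \ref{lem:num}. Otherwise $\sum a_i^2\le b_d^2+\eta^2$. Lemma \ref{lem:num}, applied to $(0,\dots,0,\eta,b_d)$, then gives
$$
\lambda_n\sum a_i^2\le4(b_d^2+b_d\eta+\eta^2)\le\frac{4d}{d-1}b_d^2.
$$
For the last inequality, use $\eta/b_d\le1/d$ if $d\ne3$, and $\eta/b_d=14/39$ if $d=3$. By \eqref{eq:B}, this completes the proof of Theorem \ref{key}, and hence of Theorem \ref{main}. \qed

\end{document}
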